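\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{qn}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hyp}{{\mathbb H}^3}
\newcommand{\D}{{\mathbb D}^3}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\til}{\widetilde}
\newcommand{\diam}{\operatorname{diam}_e}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Cannon-Thurston Maps without Model Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Mj's theorem that every finitely generated Kleinian
group has a Cannon-Thurston map, and that this map identifies exactly the
points prescribed by the ending laminations. Parabolics and compressible ends
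are allowed. The proof starts from tameness. It uses neither the Minsky model
nor the earlier theorem for surface groups, which it reproves.
\end{abstract}

\subjclass[2020]{57K32, 30F40 (Primary); 20F67 (Secondary)}
\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finitely generated Kleinian group with limit set $L_G\subset S^2$.
Write $\partial G$ for its relative hyperbolic boundary, that is, the limit set
of a geometrically finite group isomorphic to $G$ with the same parabolics. The
following question goes back to Problem 14 of Thurston \cite{Th82}.

\begin{qn}\label{qn}
Is there a continuous equivariant map from $\partial G$ onto $L_G$? If so, which
points does it identify?
\end{qn}

Such a map is called a {\bf Cannon-Thurston map}. Floyd \cite{Fl} treated
geometrically finite groups, Cannon and Thurston \cite{CT} fiber groups, and
McMullen \cite{McM} punctured torus groups. Under bounded geometry hypotheses
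the map was constructed by Minsky \cite{Mi94}, Klarreich \cite{Kl}, Bowditch
\cite{Bow}, Miyachi \cite{Miy} and Souto \cite{So}. The general answer is due to
Mj \cite{Mj17}. It completes the series \cite{Mj14a,Mj14b,DM}, and it rests on
the bi-Lipschitz model built by Minsky and Brock-Canary-Minsky \cite{Mi10,BCM}
for the Ending Lamination Theorem. Our purpose is to prove Mj's theorem
independently of those six papers.

To state it, recall that each degenerate end of $\Hyp/G$ faces a subsurface of
the boundary of a compact core, and determines an {\bf ending lamination} on
that subsurface. Lift these laminations to the universal cover of the core. A
{\bf plaque} is a lifted complementary region together with its boundary leaves,
or a lifted leaf that bounds no region. A region is either a finite-sided ideal
polygon or a {\bf crown}, which is adjacent to a cusp and invariant under a
parabolic. The {\bf ideal points} of a plaque are the end-points in $\partial G$
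of its leaves together with, for a crown, the parabolic fixed point. (The
end-points exist by Proposition \ref{collapse}.)

\medskip
\noindent{\bf Theorems \ref{ct} and \ref{fibers}} (Mj). {\it Let $G$ be a
finitely generated Kleinian group. The orbit map $i$ from a Cayley graph of $G$
to $\Hyp$ extends continuously to a map $\partial i:\partial G\to L_G$. Two
distinct points have the same image if and only if they are ideal points of one
plaque, or of two crowns with the same parabolic point.}
\medskip

\begin{remark}
Thus point pre-images are the classes of the transitive closure of the relation
``end-points of a leaf'', as in \cite{Mj17}. In that formulation the lines from
the parabolic point of a crown to its vertices must be counted as leaves; this is
forced by continuity. The statement in \cite{Mj17} assumes that every degenerate
end admits a Minsky model. No such assumption is made here.
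\end{remark}

The proof has three ingredients.
\begin{enumerate}
\item[a)] If a simple curve is realized far out in an end, then the convex cores
of its complementary subsurfaces lie equally far out (Proposition \ref{hull}).
The reason is that the boundary of such a core has bounded area.
\item[b)] There is a sequence of surfaces leaving the end at linear speed, in
which consecutive surfaces share a curve (Proposition \ref{chain}). It is
obtained by erasing loops from arbitrary paths in the curve graph. About this
graph we need to know only that it is connected.
\item[c)] In a finite cover, a surface dual to one cohomology class cuts the core
into geometrically finite pieces (Lemma \ref{phi}). This lets us treat surface
groups, free groups and all other groups at once.
\end{enumerate}

Several ideas are borrowed. Ingredient (a) is a version of the graph
quasiconvexity of split components in \cite{Mj14a}. Collapsing Margulis tubes,
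following points out of the end along rays, and using the Masur domain to get
incompressibility all come from \cite{Mj14a,Mj17}. Estimates related to (b) appear
in Brock-Bromberg \cite{BB}, and Leininger-Mj-Schleimer \cite{LMS} follow
complementary regions along paths in the curve complex. Prolonging discs through
an end so that they separate $\Hyp$ is the method of Miyachi and Souto. Our map
$\Phi$ below resembles the end-point maps of quasigeodesic flows \cite{Cal,Fra},
and its image resembles the zippers of Calegari-Loukidou \cite{CL}. The new
points are that (a) and (b) need no model, and that together with (c) they allow a
separation argument to replace the ladders, retractions and electro-ambient
quasigeodesics of the existing proof.

\subsection{Outline and Scheme of Proof}
Section \ref{prel} lists the results that we quote. In Section \ref{ends} we
attach to each point $y$ on the boundary of the lifted core a geodesic ray, so
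that the rays vary continuously and leave the manifold uniformly. In a degenerate
end the end-point $\Phi(y)$ of the ray is the limit of the positions of $y$ on the
surfaces of (b). The limit exists because, by (a), the steps are summable.

In Section \ref{exist} we prolong the lifts of the surface of (c) along these
rays. The resulting walls separate $\Hyp$, and all but finitely many of them are
small. Hence they cut off small sets, and continuity follows. Section \ref{preim}
uses the same walls, and walls erected over leaves, to find the point pre-images.
Section \ref{appl} records two consequences.

\section{Preliminaries}\label{prel}

We use the ball model $\Hyp\subset\D$. Distances are hyperbolic, and $\diam$
denotes Euclidean diameter. Convex sets that leave every compact subset of $\Hyp$
have $\diam\to0$. Basic facts on thick-thin decompositions, pleated surfaces and
convex cores \cite{ThN,EM} are used freely.

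Elementary groups need no discussion, and passing to a subgroup of finite index
changes neither $\partial G$ nor $L_G$. So we take $G<PSL_2(\mathbb C)$
non-elementary and torsion-free. (For a group with torsion, the laminations in the
theorem are those of a torsion-free subgroup of finite index.)

\subsection{Cores and Ends}
Let $N=\Hyp/G$ and fix a small Margulis constant $\epsilon$. A {\bf tube} is a
closed $\epsilon$-Margulis tube. The {\bf cusps} are open horoball quotients with
disjoint closures, chosen to miss the tubes and to contain the rest of the
$\epsilon$-thin part. Let $N_0$ be their complement and $\pi:N\to N_0$ the nearest
point retraction. The {\bf depth} of a point is its distance from $N_0$.

\begin{theorem}[Tameness \cite{Ag,CG}]\label{tame}
There is a compact core $C\subset N_0$ such that $P=C\cap\partial N_0$ consists of
the tori of $\partial N_0$ and a core annulus of each other component, and such
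that the closure of each component of $N_0\setminus C$ is a product
$E=S\times[0,\infty)$. Here $S=S\times\{0\}$ is the closure of a component of
$\partial C\setminus P$, and $E\cap\partial N_0=\partial S\times[0,\infty)$.
\end{theorem}

We call $E$ an {\bf end} and $S$ its {\bf side}. Both are {\bf degenerate} if $E$
meets the convex core of $N$ in a non-compact set. We always write
$U\cong\Sigma\times[0,\infty)$ for the component of $N\setminus\Int C$ containing
$E$, where $\Sigma\supset S$ is a component of $\partial C$. Note that $S$ is
incompressible in $U$.

Let $X$ be the universal cover of $C$ and $i:X\to\Hyp$ its inclusion, which we
usually suppress. By Thurston's uniformization theorem \cite{Mo}, $(C,P)$ is also
a core, as in Theorem \ref{tame}, of a geometrically finite manifold $N'$. This
embeds $X$ in a second ball, where its closure is $\widehat X=X\cup\partial G$.

\subsection{Ending Laminations}
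Give each non-torus component of $\partial C$ a hyperbolic {\bf reference metric}
in which the annuli of $P$ are narrow collars of geodesics. A {\bf curve} on a
side $S$ is an isotopy class of essential, non-peripheral simple closed curves.
It is a {\bf meridian} if it is trivial in $G$. Curves $\alpha_n$ {\bf tend to} a
minimal filling lamination $\lambda$ if all their limits in $\mathcal{PML}(S)$ are
supported on $\lambda$. In that case all their Hausdorff limits contain $\lambda$.
Also, by continuity of intersection number, any curves $\beta_n$ that meet
$\alpha_n$ a bounded number of times tend to $\lambda$.

\begin{theorem}[Thurston, Bonahon, Canary \cite{ThN,Bon,Ca93}]\label{el}
Let $E$ be a degenerate end with side $S$.
\begin{enumerate}
\item There is a sequence of $1$-Lipschitz maps from complete finite area
hyperbolic structures on $\Int S$ to $\pi^{-1}(E)$, homotopic in $U$ to the
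inclusion, whose images leave every compact set.
\item There is a minimal filling lamination $\lambda$ on $S$, the ending
lamination, with the following property. If curves $\alpha_n$ are homotopic in $U$
to closed geodesics in $\pi^{-1}(E)$ that leave every compact set, then the
$\alpha_n$ tend to $\lambda$.
\item The lamination $\lambda$ lies in the Masur domain of $S$. In particular no
sequence of meridians tends to $\lambda$.
\end{enumerate}
\end{theorem}

See also \cite[Section 2]{Oh} and \cite{NS} for compressible sides in the presence
of cusps. The maps in (1) are simplicial hyperbolic surfaces, uniformized by means
of Ahlfors' lemma. In (2), homotopy in $U$ is the same as homotopy in
$\pi^{-1}(E)$, since curves are non-peripheral.

We realize $\lambda$ in the reference metric. It has no isolated leaves, so the
plaques partition the universal cover $\til S$. A crown is bounded by one line of
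$\partial\til S$ and a bi-infinite chain of leaves. The images of plaques in
$\partial X$ are also called plaques.

\subsection{Subgroups}

\begin{theorem}[Covering Theorem \cite{ThN,Ca96}]\label{cover}
Let $N$ have infinite volume and let $\Gamma<G$ be finitely generated. If
$\Hyp/\Gamma$ has a degenerate end, then $\Hyp/\Gamma\to N$ is finite-to-one on
that end, and $\Gamma$ contains a conjugate of a finite index subgroup of the image
of $\pi_1(S)$, for some degenerate side $S$ of $N$.
\end{theorem}

\begin{theorem}[Floyd, Tukia \cite{Fl,Tu}]\label{gf}
If an isomorphism between geometrically finite Kleinian groups preserves
parabolics in both directions, then the induced map of orbits extends continuously
to a homeomorphism of limit sets.
\end{theorem}

\begin{theorem}[{\cite[Theorem 10.5]{He}}]\label{hempel}
Let $M$ be a compact orientable irreducible $3$-manifold and $Y\subset\partial M$
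a compact connected incompressible surface with $\chi(Y)<0$. If $\pi_1(Y)$ has
finite index in $\pi_1(M)$, then either $(M,Y)\cong(Y\times I,Y\times\{0\})$, or
the index is two and $Y$ is the $\partial I$-bundle of a twisted $I$-bundle
structure on $M$.
\end{theorem}

\noindent{\bf Standing Assumption:} {\it $N$ has a degenerate end, and every side
has genus at least two.}

\smallskip
This loses nothing. If no end is degenerate, Theorem \ref{gf} is all we need.
Next, by residual finiteness there is a finite regular cover in which every annulus
of $P$ unwraps at least four times. A side upstairs, capped off with discs, covers
a side downstairs capped off with cone points of order at least four. The latter
orbifold is hyperbolic, so the genus upstairs is at least two. The cusps, the core
and the ending laminations lift to the corresponding objects of the cover.

\section{Geometry of the Ends}\label{ends}

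Let $\partial_0C$ be the union of the sides and the tori of $P$, and let
$\partial_0X$ be its pre-image in $X$. This section proves the following.

\begin{theorem}\label{comb}
There is a proper map $F:\partial_0C\times[0,\infty)\to N$ such that $F(y,0)=y$,
$F(y,t)\notin C$ for $t>0$, and $F(y,\cdot)$ restricts on $[1,\infty)$ to a unit
speed geodesic at distance more than $1$ from $C$.

For $y\in\partial_0X$ let $\tau(y)\subset\Hyp$ be the lifted path from $y$, called
its {\bf track}, and let $\Phi(y)\in S^2$ be its end-point. Then $\Phi$ is
continuous, and it is constant on each plaque. Over a non-degenerate side its
values lie outside $L_G$, and over a torus its value is the corresponding parabolic
point.
\end{theorem}

Over a torus, use the rays going straight up the cusp. In a non-degenerate end the
distance to the convex core is a proper function. Push $S$ out until it is further
from the convex core than the whole $1$-neighborhood of $C$, and then use the rays
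pointing directly away from the convex core.

From now on fix a degenerate end $E$, with $S$, $U$ and $\lambda$ as above. The
words ``bounded'' and ``large'', and the letter $c$, refer to constants that depend
only on $N$ and the choices made for it. The value of $c$ may change from line to
line.

\subsection{Heights}
A {\bf cell} is a tube, or a closed ball of radius $2$ in the path metric of $N_0$
about a point of a fixed maximal $1$-separated set. The cells form a locally finite
cover of $N_0$ by compact path connected sets. Put $h=0$ on
$\overline{N_0\setminus E}$. For other $x\in N_0$ let the {\bf height} $h(x)$ be
the least number of cells in a chain joining $\overline{N_0\setminus E}$ to $x$.
The sets $\{h\le k\}\subset N_0$ are connected and meet $E$ in compact sets. Extend
$h$ to $N$ as $h\circ\pi$, and lift both height and depth to $\Hyp$. At depth $r$
the map $\pi$ expands lengths by at most $e^r$. Hence
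\begin{equation}\label{lip}
|h(x)-h(y)|\ \text{ is bounded in terms of $d(x,y)$ and the depth of $x$.}
\end{equation}

A set {\bf sits at height $k$} if depth and $|h-k|$ are bounded on it. It is
{\bf level} if it sits at some height. Tubes are level, and so are bounded
neighborhoods of level sets. We use two further remarks.
\begin{enumerate}
\item[(L1)] A connected set is level if it has a point of bounded depth and is
covered by boundedly many closed sets, each of them level or of bounded diameter.
\item[(L2)] If $g\in G$ is loxodromic and $L$ is bounded, then the convex set
$\{x:d(x,gx)\le L\}$ is level. Indeed, displacement decays exponentially as one
moves toward the axis. So this set projects into a bounded neighborhood of a tube,
or of a closed geodesic of length at most $L$.
\end{enumerate}

By K\"onig's lemma there is an infinite chain of cells $B_1,B_2,\dots$ with
$k-1\le h\le k$ on $B_k$. Choose $p_0\in B_1$ of height zero and
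$p_k\in B_k\cap B_{k+1}$. Join $p_{k-1}$ to $p_k$ by a path $\rho_k\subset B_k$. In
a ball we take $\rho_k$ of length at most $4$. In a tube we go radially to the core
geodesic, along it, and radially out. Let $\rho$ be the proper ray
$\rho_1\rho_2\cdots$.

For $x,y\in\Hyp$ let $H(x,y)$ be the minimum of $h$ over $x$, $y$ and the points of
depth zero on the segment $[x,y]$.

\begin{lemma}\label{frink}
\begin{enumerate}
\item Given a compact subset of $N$, the projection of $[x,y]$ misses it whenever
$H(x,y)$ is large enough. In particular $\diam[x,y]\to0$ as $H(x,y)\to\infty$.
\item There is $A>0$ such that $H(x,z)\ge\min\{H(x,y),H(y,z)\}-A$ for all $x,y,z$.
\item There is $\theta\in(0,1)$ such that $q=\theta^H$ satisfies
$q(x_0,x_m)\le2\sum_{j<m}q(x_j,x_{j+1})$ for all $x_0,\dots,x_m$, $m\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start at a point of $[x,y]$ of depth $r$ and move along the segment in the
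direction of decreasing depth. Within distance $r+1$ we reach a point that is
counted in $H(x,y)$. This gives (1). Each point of $[x,z]$ is within distance $1$
of $[x,y]\cup[y,z]$, so together with \eqref{lip} it also gives (2).

Part (3) is Frink's argument \cite{Fri}. Let $\theta^{2A}=1/2$, so that
\[q(x,w)\le2\max\{q(x,y),q(y,z),q(z,w)\}.\]
Let $s$ be the sum in (3). Choose $j$ so that the terms before the $j$th, and the
terms after it, each sum to at most $s/2$. By induction on $m$, each of
$q(x_0,x_j)$, $q(x_j,x_{j+1})$ and $q(x_{j+1},x_m)$ is at most $s$.
\end{proof}

\subsection{Good Surfaces}
A {\bf truncated metric} on $S$ is obtained from a complete finite area hyperbolic
metric by cutting along horocycles of length $\epsilon/2$. In such a metric $S$ is
a union of boundedly many thin collars and sets of bounded diameter. By Bers'
theorem there is therefore $L_0$ such that every point lies on a loop of length at
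most $L_0$ that represents a curve.

\begin{defn}
A {\bf good surface} is a map $f:S\to U$ that is $1$-Lipschitz for some truncated
metric, is homotopic in $U$ to the inclusion, and stays at distance more than $1$
from $C$. Its height $h(f)$ is the minimum of $h$ on $f(S)$. A curve $\alpha$ is
{\bf adapted} to $f$ if it has length at most $L_0$, or if $f$ is a pleated surface
made of ideal triangles spun about a pants decomposition containing $\alpha$.
\end{defn}

Theorem \ref{el}(1) provides good surfaces. By the next lemma they have arbitrarily
large height. We also write $f$ for the lift $\til S\to\Hyp$, which is equivariant
under a fixed homomorphism $\pi_1(S)\to G$ induced by the inclusion. The first
assertion below is the bounded diameter lemma of Thurston and Bonahon.

\begin{lemma}\label{good}
The image of a good surface $f$ is level. If $h(f)$ is large, then:
\begin{enumerate}
\item Every curve $\alpha$ that has bounded length, or is adapted to $f$, is
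homotopic in $U$ to a closed geodesic $\alpha^*$ sitting at height $h(f)$.
\item $\pi f(S)$ meets $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
In $U$, a curve is neither null-homotopic nor homotopic into a cusp. A loop of
length at most $\epsilon$ on $f(S)$ that is trivial in $N$ can be coned off in $U$.
Hence the thin collars of $S$ map into the thin part of $N$, and so into tubes.
Also $f(S)$ does not lie in a cusp. By (L1) it is level.

If $h(f)$ is large, a bounded neighborhood of $f(S)$ lies in $U$. Inside such a
neighborhood, a trivial loop of bounded length can be coned off, and a parabolic
one can be pushed into its cusp. So curves of bounded length are loxodromic, and
(L2) gives (1) for them. In the pleated case $\alpha^*\subset f(S)$.

Since $f(\partial S)$ lies in the cusps and $h(f)>0$, the map $\pi f$ takes
$(S,\partial S)$ to $(S,\partial S)\times[0,\infty)$. It is $\pi_1$-injective, so
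its projection to $(S,\partial S)$ has degree $\pm1$. It therefore meets every
proper ray in $E$ that starts on $S$.
\end{proof}

\subsection{Convex Hulls of Subsurfaces}

\begin{lemma}\label{top}
Let $\alpha$ be adapted to a good surface of large height. Let $Y$ be a component
of $S$ cut along $\alpha$, and let $\Gamma$ be the image of $\pi_1(Y)$ in $G$. Then
every curve disjoint from $\alpha$ is loxodromic, $\pi_1(Y)\cong\Gamma$, and
$\Gamma$ is geometrically finite and of infinite index. The boundary of its convex
core is connected and has Euler characteristic $2\chi(Y)$.
\end{lemma}

As usual, the boundary of a two-dimensional convex core means its double.

\begin{proof}
{\bf Step 1:} {\it Every curve meeting $\alpha$ at most twice is loxodromic.}
If this failed at arbitrarily large heights, Lemma \ref{good}(1) and Theorem
\ref{el}(2) would give non-loxodromic curves $\beta_n$ tending to $\lambda$. By
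Theorem \ref{el}(3) we may assume them parabolic. If $S$ has no meridian, then
$\pi_1(S)$ is a Kleinian group with finitely many cusps, so there are only finitely
many parabolic curves, a contradiction.

If $S$ has a meridian, it is enough to show that each parabolic curve $\beta$ is
disjoint from one. Choose a meridian $m$ meeting $\beta$ least, and consider the
tree dual to the lifts to $X$ of a disc bounded by $m$. These lifts miss the
pre-image of $P$, so parabolics fix vertices of the tree. If $\beta$ meets $m$, the
periodic path traced in the tree by a lift of $\beta$ must therefore backtrack.
Surgery of $m$ along the backtracking arc gives two loops that are trivial in $G$
and meet $\beta$ less often. At least one is essential in $S$, a contradiction.

\smallskip
{\bf Step 2:} {\it Injectivity and index.}
Regard $Y$ as a component of the complement of an open annulus $A_\alpha$ about
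$\alpha$. It is incompressible by Step 1 and the Loop Theorem. Suppose $\Gamma$ has
finite index, and apply Theorem \ref{hempel} to $C$. In the twisted case
$\partial C\setminus Y$ consists of vertical annuli, so $A_\alpha$ is one of them.
Take the vertical disc over an essential arc of the base with both ends under
$A_\alpha$. In the product case $\partial C\setminus\Int Y$ is a copy of $Y$, so
beyond $A_\alpha$ lies a second component $Y'$ of $S\setminus A_\alpha$. Take an
essential arc in $Y'\cup\overline{A_\alpha}$ with both ends on $Y$; together with
its copy in $Y$ it bounds a disc. In both cases we have a meridian in $S$ meeting
$\alpha$ twice, contrary to Step 1.

\smallskip
{\bf Step 3:} {\it The cusps of $\Gamma$ correspond to the circles of
$\partial Y\cap\partial S$.}
A maximal parabolic subgroup of the free group $\Gamma$ is generated by a simple
closed curve $a$ in the pre-image of $\Int P$ in $X/\Gamma$. This curve is disjoint
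from the homeomorphic lift of $Y$. By the relative core theorem \cite{McC},
$X/\Gamma$ has an irreducible compact core whose boundary contains $Y\cup a$. By
Theorem \ref{hempel} this core is $Y\times I$. So $a$ is homotopic in it to a simple
closed curve in $Y$, and by Step 1 that curve is parallel to $\partial S$.

\smallskip
{\bf Step 4:} {\it Geometric finiteness.}
Since $\Gamma$ is free, the core of $\Hyp/\Gamma$ given by Theorem \ref{tame} is a
handlebody. The circles of $\partial Y\cap\partial S$ are independent in $H_1(Y)$,
because $Y$ has a further boundary circle. So the parabolic annuli do not separate
the boundary of the handlebody, and $\Hyp/\Gamma$ has exactly one end. Its side has
Euler characteristic $2\chi(Y)$. If this end were degenerate, Theorem \ref{cover}
would make $\Hyp/\Gamma\to N$ a finite cover, contrary to Step 2.
\end{proof}

Whenever $\alpha$ is adapted to $f$, we reparametrize $f$ by an isotopy of $S$ so
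that the geodesic representative of $\alpha$ is the reference geodesic. An
{\bf $\alpha$-region} is the closure $\til Y$ of a component of the complement of
its lifts in $\til S$.

\begin{prop}\label{hull}
Let $\alpha$ be adapted to a good surface $f$ of large height, and let $\til Y$ be
an $\alpha$-region. Let $\Gamma<G$ be the image of its stabilizer, $K$ the convex
hull of $L_\Gamma$, and $r:\Hyp\to K$ the nearest point retraction.
\begin{enumerate}
\item The segments $[f(y),rf(y)]$, $y\in\til Y$, sit at height $h(f)$.
\item $K$ misses the closed $2$-neighborhood of $X$, and $h\ge h(f)-c$ at every
point of $K$ of depth zero.
\end{enumerate}
\end{prop}

\begin{proof}
(1) In the pleated case the vertices of the triangles lie in $L_\Gamma$, so
$f(\til Y)\subset K$. Otherwise $\alpha$ has bounded length. Every point of $Y$ is
then a bounded distance in $Y$ from $\alpha$, or from a collar too thin to be
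crossed by $\alpha$. So it lies on a loop in $Y$ of bounded length that represents
a curve. By Lemma \ref{good}, some loxodromic $g\in\Gamma$ moves $f(y)$ a bounded
distance. The map $r$ is $1$-Lipschitz and commutes with $g$, so $g$ moves $rf(y)$
no further. Now apply (L2).

(2) Put $Q=K/\Gamma$ and $V=rf(\til Y)\subset K$. The set $V$ is connected, sits at
height $h(f)$, and accumulates at every point of $L_\Gamma$. Since $\Gamma$ is
geometrically finite, the points of $Q$ of depth at most a given number form a
compact set.

Starting on $V$, follow a segment from (1), then travel in $f(S)$ and cross to
$\rho$ by Lemma \ref{good}(2), and then go out along $\rho$. This path has bounded
depth and is proper in $N$, so its lift leaves $K$. Hence $\partial Q$ has a point
$x_0$ of bounded depth with $h(x_0)\ge h(f)-c$.

Fix $\delta<\epsilon$, independent of $f$, so small that any point moved at most
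$\delta$ by a parabolic has depth greater than $2$, and is deeper than $x_0$ and all
of $V$. By Lemma \ref{top}, $\partial Q$ is a connected hyperbolic surface of
bounded area. It is a union of cusps and boundedly many collars, both foliated by
essential circles of length at most $\delta$, and of boundedly many sets of bounded
diameter. Let $R$ be $\partial Q$ minus these cusps. It is connected, and contains
$x_0$ and all points of $\partial Q$ of depth at most $2$.

We claim that $R$ is level. By (L1) it suffices to show that each collar is level.
A collar with loxodromic core maps into a tube. For any other collar, let
$J\subset\partial K$ be a lift of one of its circles. Then $J$ is a closed curve if
the core is trivial in $\Gamma$, and a line with both ends at a parabolic point
otherwise. So $\overline J$ is a Jordan curve in the sphere
$\partial K\cup L_\Gamma$.

Each of the two open discs bounded by $\overline J$ meets $L_\Gamma$. For closed
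$J$ this holds because the circle is essential in $\partial Q$. In the parabolic
case, a disc missing $L_\Gamma$ would be a copy of one side of a lift of the circle
to the universal cover of $\partial Q$. Such a side contains a translate of every
complete geodesic, and in particular of one that is straight in $\Hyp$. The closure
of the disc would then contain two points of $L_\Gamma$, which it does not.

Cone $\overline J$ geodesically to one of its points, using the ideal point in the
parabolic case. This gives a singular disc in the ball $K\cup L_\Gamma$ with
boundary $\overline J$, so it separates two points of $L_\Gamma$. Hence $V$ meets
the cone. (If $K$ is planar, thicken it to a lens bounded by its double, and
project.) In the parabolic case this is impossible, because the cone lies in a
horoball of points moved at most $\delta$. In the trivial case it puts $J$ within
$\delta$ of the level set $V$. The claim follows.

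Since $x_0\in R$, we have $h\ge h(f)-c$ on $R$. Let $Z\subset\Hyp$ be the union of
the closed $2$-neighborhood of $X$ and the points of depth zero with $h<h(f)-c$. It
is connected, and for large $h(f)$ it misses $\partial K$. So $K$ contains $Z$ or is
disjoint from it. In the first case $X/\Gamma$ would be compact, whereas $\Gamma$
has infinite index.
\end{proof}

\begin{cor}\label{step}
Let $\alpha$ be adapted to good surfaces $f$ and $f'$ of large height. Then
$|h(f)-h(f')|\le c$, and $H(f(y),f'(y'))\ge h(f)-c$ whenever $y$ and $y'$ lie in one
$\alpha$-region.
\end{cor}

\begin{proof}
The geodesic $\alpha^*$ sits at both heights. For the second assertion apply Lemma
\ref{frink}(2) to the points $f(y)$, $rf(y)$, $rf'(y')$, $f'(y')$. The middle segment
lies in $K$.
\end{proof}

\subsection{Constructing a Chain of Surfaces}

\begin{prop}\label{chain}
There are good surfaces $f_0,f_1,\dots$ and curves $\gamma_n$ adapted to both $f_n$
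and $f_{n+1}$, such that the sequence $h(f_n)$ takes each value a bounded number of
times.
\end{prop}

\begin{proof}
Fix a curve $\omega$. Call a good surface {\it high} if its height is at least
$k_0$, where $k_0$ is so large that the preceding results apply. By Lemma
\ref{good}(1) we may also assume that $\omega$ is adapted to no high surface. Two
high surfaces are {\it neighbors} if some curve is adapted to both.

\smallskip
{\bf Step 1:} {\it Every high surface is joined by a sequence of neighbors to one
of height at most $k_0+c$.}
Let $\alpha$ be adapted to a high surface $f$, and let $\beta$ be disjoint from
$\alpha$. Extend $\alpha\cup\beta$ to a pants decomposition. By Lemma \ref{top} its
curves are loxodromic and its pants are incompressible. So there is a pleated
surface $f'$ spun about it, and $f'$ maps each $\alpha$-region into the
corresponding hull $K$. The segment $[f(y),f'(y)]$ lies within distance $1$ of
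$[f(y),rf(y)]\cup K$. By Proposition \ref{hull} it stays at distance more than $1$
from $X$. The straight homotopy thus shows that $f'$ is good. Its image is level and
contains $\alpha^*$, so $|h(f)-h(f')|\le c$.

If $f'$ is high we can repeat this, with $\beta$ in place of $\alpha$. Do so along a
path from $\alpha$ to $\omega$ in the curve graph. The height must fall below $k_0$
at some stage, and we stop just before.

\smallskip
{\bf Step 2:} {\it Labels.}
For each high $f$ choose $y$ with $\pi f(y)\in\rho$, and a curve represented by a
loop of length at most $L_0$ through $y$. Call this curve the {\it label} of $f$. It
is adapted to $f$. We claim that the surfaces of height $k$ have boundedly many
labels.

Such a label is homotopic in $U$ to a loop of bounded length based on some $\rho_j$
with $|j-k|\le c$. By the choice of $\rho_j$, either $B_j$ is a tube containing the
loop, or the loop is a bounded distance from $p_{j-1}$ or $p_j$. A tube in $U$
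carries at most one curve, since curves are primitive in $\pi_1(U)$. The loops of
bounded length at $p_j$ either all lie in one tube, or the injectivity radius at
$p_j$ is bounded below. In the second case they fall into boundedly many based
homotopy classes, and the homotopies take place near $p_j$, hence in $U$. The same
holds at $p_{j-1}$. Distinct curves are not homotopic in $U$, so the claim follows.

\smallskip
{\bf Step 3:} {\it Erasing loops.}
Join two labels by an edge if they label neighboring surfaces. This graph is locally
finite by Step 2 and Corollary \ref{step}. It is infinite, because there are
surfaces of arbitrarily large height. By Step 1 it has finitely many components. So
it contains an infinite path $\sigma_0,\sigma_1,\dots$ with distinct vertices. Let
$f_{2k}$ and $f_{2k+1}$ be neighbors labelled $\sigma_k$ and $\sigma_{k+1}$. Then
$f_{2k+1}$ and $f_{2k+2}$ are also neighbors, since they have the same label. Each
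label is used at most twice, and Step 2 completes the proof.
\end{proof}

\subsection{Constructing the Rays}

\begin{proof}[Proof of Theorem \ref{comb}]
Two simple closed geodesics are in minimal position in every hyperbolic metric. So
we can parametrize $f_n$ so that both $\gamma_{n-1}$ and $\gamma_n$ are reference
geodesics. By Corollary \ref{step} and Lemma \ref{frink}(3),
\[
q\big(f_n(y),f_m(y)\big)\le c\sum_{j\ge n}\theta^{h(f_j)}
\qquad(y\in\til S,\ m>n).
\]
By Proposition \ref{chain} the right side tends to $0$ as $n\to\infty$. By Lemma
\ref{frink}(1), the maps $f_n$ converge uniformly in $\D$ to a continuous equivariant
map $\Phi:\til S\to S^2$. Moreover, for large $n$ all the rays $[f_n(y),\Phi(y))$
project outside any given compact subset of $N$.

Fix $n$ for which these rays stay at distance more than $1$ from $X$. On
$S\times[0,1]$ let $F$ be a homotopy from the inclusion to $f_n$ that leaves $C$ at
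once. On $S\times[1,\infty)$ let $F$ follow the rays. For each $m$ the distance
$d(f_n(y),f_m(y))$ is bounded independently of $y$. So, after a time independent of
$y$, the ray from $f_n(y)$ stays within distance $1$ of the ray from $f_m(y)$. Hence
$F$ is proper.

Finally, the $\gamma_n$ tend to $\lambda$, so a subsequence has a Hausdorff limit
$\mu\supset\lambda$. Suppose $y$ and $y'$ lie on one leaf, or in one complementary
region, of the lift of $\mu$. Along the subsequence they are limits of points
$y_n,y_n'$ lying in one $\gamma_n$-region. Corollary \ref{step} gives
$\diam[f_n(y_n),f_n(y_n')]\to0$, so $\Phi(y)=\Phi(y')$. A plaque is a countable union
of such leaves and regions. Its image under $\Phi$ is thus countable and connected,
hence a point.
\end{proof}

\section{Cannon-Thurston Maps for Finitely Generated Kleinian Groups}\label{exist}

A track consists of an arc of bounded diameter and a geodesic ray. Since $F$ is
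proper,
\begin{equation}\label{small}
\diam\tau(y)\to0\quad\text{as $y$ leaves every compact subset of $\partial_0X$.}
\end{equation}

\subsection{Constructing Walls}

\begin{lemma}\label{phi}
There is a homomorphism $\phi:G\to\Z$ that vanishes on the annuli of $P$, such that
every finitely generated subgroup of $\ker\phi$ is geometrically finite, both for $N$
and for $N'$.
\end{lemma}

\begin{proof}
A side $S$ contains loops $a,b$ with algebraic intersection number $1$. Suppose both
were rationally homologous in $C$ to combinations $a',b'$ of the cores of the annuli.
Then $a-a'$ and $b-b'$ would lie in the kernel of $H_1(\partial C;\Q)\to H_1(C;\Q)$
and have intersection number $1$. But this kernel is isotropic. So a generic $\phi$
vanishing on the annuli is non-zero on $\pi_1(S)$ for every side $S$, and hence on
all its finite index subgroups. Apply Theorem \ref{cover}.
\end{proof}

For a finitely generated $\Gamma<\ker\phi$ let $\partial\Gamma\subset\partial G$ be
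its limit set for $N'$. Theorem \ref{gf} gives:
\begin{enumerate}
\item[($*$)] On any subset of $X$ within bounded distance of a $\Gamma$-orbit, $i$
extends continuously by a bijection $\partial\Gamma\to L_\Gamma$.
\end{enumerate}

Represent $\phi$ by a smooth map $C\to S^1$ that is constant on the annuli of $P$
and affine on its tori. The pre-image of a generic point is a compact surface that
misses the annuli and meets the tori in essential circles. It need not be
incompressible. The components of its pre-image in $X$ are the {\bf walls}, and they
cut $X$ into {\bf pieces}. The stabilizer of a wall or piece acts cocompactly on it,
and is a finitely generated subgroup of $\ker\phi$. We write $G_W$ for the stabilizer
of a wall $W$.

Since $X$ is simply connected, each wall separates it. Fix $o\in X$ off the walls,
and let $D_W\subset X$ be the closed side of $W$ that does not contain $o$.

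\begin{lemma}\label{walls}
\begin{enumerate}
\item For each $\eta>0$, only finitely many walls have $\diam D_W\ge\eta$. This holds
for the embeddings of $X$ given by both $N$ and $N'$.
\item If $z\in L_G$ is a limit of points of $X$ from each side of $W$, then
$z\in L_{G_W}$, or $z=\Phi(y)$ for some $y\in\partial W$ that lies on a plaque.
\item If $a\in\partial G$ is a limit in $\widehat X$ of points from each side of $W$,
then $a\in\partial G_W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W^+$ be the union of $W$ and the tracks of the points of $\partial W$. It is the
image of a proper map to $\Hyp$ of a surface without boundary, and it meets $X$ only
in $W$. Points of $X$ on opposite sides of $W$ are joined by a path that crosses $W^+$
once. By invariance of mod $2$ intersection numbers,
\begin{equation}\label{sep}
\text{every path in $\Hyp$ between the two sides of $W$ meets $W^+$.}
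\end{equation}

Since $G_W$ is geometrically finite, the quotient by $G_W$ of the convex hull of $W$
has compact $\delta$-thick part for every $\delta>0$. So it maps properly to $N$.
There are finitely many orbits of walls, and therefore their convex hulls form a
locally finite family. Hence $\diam W\to0$ along any sequence of distinct walls, and
by \eqref{small} also $\diam W^+\to0$. So, with finitely many exceptions, $W^+$ lies in
a Euclidean ball of diameter less than $\eta$ that misses $o$. The complement of that
ball in $\Hyp$ is connected, and by \eqref{sep} the ball contains $D_W$. This proves
(1) for $N$.

In (2), short Euclidean segments near $z$ join the two sides of $W$. By \eqref{sep},
$z$ is a limit of points of $W^+$. If these lie on $W$, or on tracks $\tau(y_k)$ with
$y_k$ leaving compact sets, then $z\in L_{G_W}$ by \eqref{small}. Otherwise
$z=\Phi(y)$ for some $y\in\partial W$. As $z\in L_G$, the point $y$ does not lie over a
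non-degenerate side. If it lies over a torus, then its component of $\partial W$ is
invariant under a parabolic fixing $z$, and again $z\in L_{G_W}$.

Theorem \ref{comb} and the arguments just given apply equally to $N'$, which has no
plaques. This gives (3) and the rest of (1).
\end{proof}

\subsection{Continuity}

\begin{theorem}[Cannon-Thurston maps exist]\label{ct}
The inclusion $i:X\to\Hyp$ extends continuously to $\widehat X\to\D$.
\end{theorem}

\begin{proof}
Let $x_n,y_n\in X$ tend to $a\in\partial G$ in $\widehat X$, with $i(x_n)\to z$ and
$i(y_n)\to w$. It suffices to show that $z=w$. Let $\eta>0$. By Lemma \ref{walls}(1)
there is a connected finite union of pieces $X_\eta\ni o$ such that
$\diam i(D_W)<\eta$ for every wall $W$ in its frontier. These sets $D_W$ cover the rest
of $X$. If one of them contains both $x_n$ and $y_n$ infinitely often, then
$|z-w|\le\eta$.

Otherwise we find $x_n'\in X_\eta$ that tend to $a$ and satisfy
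$|i(x_n)-i(x_n')|<\eta$. After passing to a subsequence there are three cases.
\begin{enumerate}
\item[a)] If $x_n\in X_\eta$, take $x_n'=x_n$.
\item[b)] If $x_n\in D_{W_n}$ for distinct frontier walls $W_n$, take any
$x_n'\in W_n$. These tend to $a$ by Lemma \ref{walls}(1) for $N'$.
\item[c)] If all $x_n$ lie in $D_W$ for one frontier wall $W$, then the $y_n$ eventually
do not. So $a\in\partial G_W$ by Lemma \ref{walls}(3), and we take $x_n'\in W$ tending
to $a$.
\end{enumerate}
Choose $y_n'$ in the same way. The stabilizers of the pieces of $X_\eta$ generate a
finitely generated subgroup of $\ker\phi$. By ($*$), $i(x_n')$ and $i(y_n')$ have the
same limit. So $|z-w|\le2\eta$, and $\eta$ was arbitrary.
\end{proof}

A Cayley graph of $G$ maps within bounded distance of an orbit in $X$. So this is the
existence statement of the Introduction. We denote the boundary map by $\partial i$.

\section{Point Pre-images}\label{preim}

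Let $\partial_\phi G$ be the union of the sets $\partial\Gamma$, over all finitely
generated $\Gamma<\ker\phi$. Any two such subgroups lie in a third. So by ($*$),
\begin{equation}\label{inj}
\text{each fiber of $\partial i$ contains at most one point of $\partial_\phi G$.}
\end{equation}

\begin{lemma}\label{basis}
If $a\in\partial G\setminus\partial_\phi G$, there are walls $W_k$ such that the
closures of the sets $D_{W_k}$ form a nested neighborhood basis at $a$ in $\widehat X$.
The fibers of $\partial i$ are totally disconnected.
\end{lemma}

\begin{proof}
Let $x_n\in X$ tend to $a$. No piece accumulates at $a$. So by Lemma \ref{walls}(1), the
sequence has finitely many terms in any given piece, and visits only finitely many of
the sets $D_W$ attached to that piece. Starting from the piece containing $o$, we find
inductively distinct walls with $D_{W_1}\supset D_{W_2}\supset\cdots$, each of these
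sets containing a subsequence. Their closures are neighborhoods of $a$ by Lemma
\ref{walls}(3), and they shrink by Lemma \ref{walls}(1).

A connected subset of a fiber, if it is not a point, contains such an $a$ by
\eqref{inj}. By Lemma \ref{walls}(3) it then meets $\partial G_{W_k}$ for all large $k$.
These sets converge to $a$ and do not contain it, contradicting \eqref{inj}.
\end{proof}

\subsection{End-points of Leaves are Identified}
Tracks lift to the universal cover $\til U\cong\til\Sigma\times[0,\infty)$, and $F$
lifts to a proper map. The rays stay at distance more than $1$ from $X$, so unit balls
about their points lift isometrically to $\til U$. Call two tracks in $\til U$
{\bf asymptotic} if, after a shift of time, the distance between them tends to $0$.
Tracks from the same plaque of $\til S$ are asymptotic. Indeed, the rays from a compact
arc in the plaque have one end-point, so they cross a small horosphere in a short arc,
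and this arc lifts.

For a plaque $\Pi\subset\partial X$ let $\partial\Pi$ be its set of accumulation points
in $\partial G$.

\begin{prop}\label{collapse}
Every leaf in $\partial X$ converges at both ends to points of $\partial G$. For each
plaque $\Pi$, the set $\partial\Pi$ is its set of ideal points, and $\partial i$ maps it
to the point $\Phi(\Pi)$.
\end{prop}

\begin{proof}
The last assertion follows from \eqref{small} and Theorem \ref{ct}.

We next show that a plaque of $\til S$ maps properly to $X$. Suppose that points $y_k$
leave the compact subsets of the plaque while their images converge in $X$. Their rays
in $\Hyp$ have the same end-point and converging initial points. So for large $k,l$ the
$k$th and $l$th rays stay within distance $1/2$ of each other. Their lifts to $\til U$
are asymptotic, and so bound a lift of the thin strip between them. Hence the initial
points of the lifted rays stay in a compact subset of $\til U$. This contradicts
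properness of the lift of $F$.

Now take a nested sequence of connected subsets of the plaque that leave every compact
set. Their closures in $\widehat X$ decrease to a continuum in a fiber of $\partial i$,
which is a point by Lemma \ref{basis}. Apply this to the tails of a half-leaf and to the
spikes of a polygon or crown. For a crown with parabolic $g$ and fundamental domain
$\Delta$, apply it also to $\bigcup_{k\ge n}g^k\Delta$ and
$\bigcup_{k\ge n}g^{-k}\Delta$; here the limit is the fixed point of $g$. This accounts
for all of $\partial\Pi$.
\end{proof}

\subsection{No Other Points are Identified}

\begin{lemma}\label{two}
Distinct plaques in $\partial X$ with the same image under $\Phi$ are crowns with the
same parabolic point. In particular at most two plaques have a given image.
\end{lemma}

\begin{proof}
Let $z$ be the common image. Rays from the two plaques are asymptotic in $\Hyp$ and stay
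away from $X$, so they lie in one component of $\Hyp\setminus X$. We may therefore lift
the plaques to one $\til\Sigma$ so that their tracks are asymptotic in $\til U$. Choose
leaves $\ell,\ell'$ of the two lifts, and a geodesic segment $I\subset\til\Sigma$ from
$\ell$ to $\ell'$.

Let $m$ be a leaf of a lifted ending lamination that crosses the interior of $I$. We
claim that $\Phi(m)=z$. The tracks from $m$ form a properly mapped half-plane
$m^+$ in $\til U$ with boundary $m$, and $m$ separates $\ell$ from $\ell'$ in
$\til\Sigma$. As in \eqref{sep}, $m^+$ meets every path in $\til U$ from $\ell$ to
$\ell'$. Leaves map properly to $X$, so by \eqref{small} the image of $m^+$ in $\Hyp$
accumulates on $S^2$ only at $\Phi(m)$. Now take points far along $\ell$ and $\ell'$. Go
up the track of the first, step across to the track of the second, and come down. By
\eqref{small}, the image of this path can be made to lie in any given neighborhood of
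$z$. It meets the image of $m^+$, and the claim follows.

Suppose that such a leaf $m$ exists, and let $\til S$ be the lifted side containing it.
By the claim, and since $\Phi$ is constant on plaques, $\Phi$ is constant on an open arc
of $I$ crossing $m$. By minimality every leaf in $\til S$ crosses a translate of this
arc, and then so do all nearby leaves. Hence $\Phi$ is locally constant on $\til S$, and
so constant. Its value is fixed by the image of $\pi_1(S)$. This is impossible, since by
Lemma \ref{top} that image contains a non-abelian free group.

So the interior of $I$ misses the laminations. It cannot enter a finite-sided polygon,
since $\ell$ and $\ell'$ would then belong to the same plaque. Thus both plaques are
crowns. By equivariance $z$ is the fixed point of the parabolic of each. A parabolic
point of rank one corresponds to a single strip in the pre-image of $P$, and at most two
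crowns abut this strip.
\end{proof}

\begin{theorem}\label{fibers}
Let $a\ne b\in\partial G$. Then $\partial i(a)=\partial i(b)$ if and only if $a$ and $b$
are ideal points of one plaque, or of two crowns with the same parabolic point.
\end{theorem}

\begin{proof}
The condition is sufficient by Proposition \ref{collapse}. Conversely, let
$\partial i(a)=\partial i(b)=z$. By Lemma \ref{two} it is enough to show that each of
$a,b$ lies in $\partial\Pi$ for some plaque $\Pi$ with $\Phi(\Pi)=z$.

By \eqref{inj} we may assume $a\notin\partial_\phi G$. Take walls $W_k$ as in Lemma
\ref{basis}. For large $k$, the points $a$ and $b$ are limits from opposite sides of
$W_k$, so Lemma \ref{walls}(2) applies to $z$. If $z\in L_{G_{W_k}}$, the fiber over $z$
meets $\partial G_{W_k}$. By \eqref{inj} this happens for only finitely many $k$. So for
large $k$ there is $y_k\in\partial W_k$ on a plaque with image $z$. There are at most two
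such plaques, and $y_k\to a$. Hence $a\in\partial\Pi$ for one of them.

The same argument applies to $b$, unless $b\in\partial\Gamma$ for some finitely generated
$\Gamma<\ker\phi$. In that case $b$ is a conical or a parabolic point of the geometrically
finite group $\Gamma$ \cite{BM}. The first possibility is excluded by a standard argument
(compare \cite{JKLO}). There would be $g_n\in\Gamma$ such that $g_na$ and $g_nb$ converge
to distinct points of $\partial\Gamma$. These have the same image under $\partial i$,
contrary to \eqref{inj}. So $b$ is fixed by a parabolic $g$. Then $g$ fixes $z$ and
permutes the plaques with image $z$, so $g^2$ preserves $\Pi$. For $y\in\Pi$ we get
$b=\lim g^{2n}y\in\partial\Pi$.
\end{proof}

\section{Applications}\label{appl}

Two known consequences of Theorem \ref{ct} are now also independent of the model
manifold.

\subsection{The Floyd Boundary}
Floyd \cite{Fl} maps the group completion of $G$ continuously to $\widehat X$. Composing
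with Theorem \ref{ct} extends the orbit map of any finitely generated Kleinian group to
its Floyd boundary. This is the conjecture of McMullen \cite{McM} treated in \cite{Mj17}.

\subsection{Local Connectivity}
For a degenerate surface group without accidental parabolics, $\partial G$ is a circle. So
its continuous image $L_G$ is locally connected. By the reduction of Anderson and Maskit
\cite{AM}, every connected limit set of a finitely generated Kleinian group is then locally
connected, as first shown in \cite{Mj14a}.

\end{document}
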